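\documentclass[a4paper,twoside]{article}

\usepackage{amsmath,amsthm,amssymb,enumerate}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Wh}{Wh}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\complexs}{\mathbb{C}}
\newcommand{\integers}{\mathbb{Z}}

\begin{document}

\title{On exotic four-manifolds of positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We construct a closed orientable topological $4$-manifold with infinitely
  many pairwise non-diffeomorphic smooth structures, each of which admits a
  metric of positive scalar curvature. It is a circle bundle over a connected
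  sum of copies of $S^1\times S^2$. Like the bordism classes of Piazza, Schick
  and Zenobi, the smooth structures arise by surgery from products of
  spherical space forms with a circle. We tell them apart by combining the
  $\rho$-invariant of a lens space with Nakamura's version of Donaldson's
  theorem for local coefficients.
\end{abstract}

\section{Introduction}

The classification of closed $4$-manifolds of positive scalar curvature is a
central open problem in the geometry of scalar curvature, see for example
\cite{BLM}. The existence of such a metric depends on the smooth structure:
if $b^+>1$, it forces the Seiberg--Witten invariants to vanish \cite{Witten}.
This leaves open how much exotic behaviour is possible \emph{within} the class
of manifolds of positive scalar curvature.

Let $E$ be a closed topological $4$-manifold. By a \emph{positive scalar
curvature smoothing} of $E$ we mean a diffeomorphism class of smooth manifolds
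which are homeomorphic to $E$ and admit a metric of positive scalar curvature.
We answer two questions.
\begin{quote}
  Can an orientable $E$ have more than one positive scalar curvature
  smoothing? Can any $E$ have infinitely many?
\end{quote}
As far as we know, neither is settled in the literature. The closest result
concerns non-orientable pairs. It follows from the classification of
Hambleton, Kreck and Teichner \cite{HKT} and from $\mathrm{Pin}^+$ bordism
\cite{KT}; compare also \cite[Section 6]{Ruberman}.

\begin{theorem}\label{theo:known}
  The sum of seven copies of $\reals P^4$ along essential circles, formed
  compatibly with a fixed $\mathrm{Pin}^+$ structure, is homeomorphic but not
  diffeomorphic to $\reals P^4\# 3(S^2\times S^2)$. Both manifolds admit
  metrics of positive scalar curvature.
\end{theorem}

The invariant behind Theorem \ref{theo:known} does not change under connected
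sum with $S^2\times S^2$. Such an invariant separates at most two smooth
structures (see the discussion in \cite{Baykur}), and it separates none on an
orientable manifold \cite{Gompf}.

Our examples are orientable and come in an infinite family. Let $E_r$ be the
total space of the principal circle bundle over $\#_r(S^1\times S^2)$ whose
Euler class has the value $4$ on each of the $r$ spheres $\{*\}\times S^2$.
Its fundamental group is $\integers/4\times F_r$, where $F_r$ is free of rank
$r$ and the fibre generates $\integers/4$.

\begin{theorem}\label{theo:main}
  For every sufficiently large $r$ there are closed oriented smooth
  $4$-manifolds $M_0=E_r, M_1, M_2,\dots$ with the following properties.
  \begin{enumerate}[(i)]
  \item Each $M_k$ is homeomorphic to $E_r$.
  \item Each $M_k$ admits a metric of positive scalar curvature. In fact,
    their Yamabe invariants have a positive lower bound independent of $k$.
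  \item No two of the $M_k$ are diffeomorphic.
  \end{enumerate}
  More precisely, smooth manifolds $M$ homeomorphic to $E_r$ have a
  diffeomorphism invariant $I(M)\subset\integers$, and $I(M_k)=k\integers$.
\end{theorem}

The plan of the proof comes from Piazza, Schick and Zenobi \cite{PSZ}, who
show that certain positive scalar curvature bordism groups in dimension $4$
are infinite. They take a null bordism of lens spaces and detect it by a
delocalized index, that is, an index which vanishes on closed manifolds. They
multiply with a circle and use a K\"unneth splitting to see that the
information survives. Finally they adjust the fundamental group by surgery.

We apply this plan to the Poincar\'e sphere and to its null bordism, the $E_8$
plumbing. The K\"unneth splitting becomes the passage to a hypersurface dual
to a class in $H^1(M;\integers)$. In our manifolds these hypersurfaces consist
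of lens spaces and Poincar\'e spheres. A delocalized index controls the number
of the former, and a theorem of Nakamura \cite{Nakamura} then controls the
number of the latter. The main new difficulty is the last step of the plan.
Ordinary surgery on the fundamental group of the Poincar\'e sphere creates
homology which destroys the invariant. We show that this group can also be
killed by relations of the form $w^4=1$, and that these can be imposed without
creating such homology.

\section{Secondary invariants of cross-sections}\label{sec:invariant}

Let $C\subset U(1)$ be the group of fourth roots of unity and let
$L=S^3/C$ be the lens space defined by scalar multiplication on
$\complexs^2$. The Hopf fibration makes $L$ a principal circle bundle over
$S^2$ with Euler number $\pm4$. Its fibres represent a generator $a$ of
$\pi_1(L)=C$. Let $P$ be the Poincar\'e homology sphere. We fix orientations
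of $L$ and $P$.

In this section $M$ is an oriented smooth $4$-manifold homeomorphic to $E_r$.
We fix a character
\[
  \chi\colon\pi_1(M)\cong C\times F_r\longrightarrow C
\]
given by projection to the first factor. Note that this factor is the set of
all torsion elements of $\pi_1(M)$.

\begin{definition}
  A \emph{spherical cross-section} of $M$ is a closed cooriented smooth
  hypersurface $Y\subset M$, possibly disconnected or empty, together with an
  oriented identification of each component with some $\pm(L\# jP)$, $j\ge0$,
  such that each $\pi_1(L)$ injects into $\pi_1(M)$. We write
  $\nu(Y)\in\integers$ for the sum of the numbers $\pm j$ over all components,
  and set
  \[
    I(M):=\{\nu(Y)\mid Y\text{ is a spherical cross-section of }M\}.
  \]
\end{definition}

Reversing the coorientation of $Y$ or the orientation of $M$ changes the sign
of $\nu(Y)$. Hence $I(M)$ is invariant under all diffeomorphisms. To compute
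it, we will show that $\nu(Y)$ depends only on the class in
$H^1(M;\integers)$ dual to $Y$. We begin with a bordism between two such
hypersurfaces.

\begin{lemma}\label{lem:bordism}
  Let $Y,Y'\subset M$ be closed cooriented smooth hypersurfaces dual to the
  same class $u\in H^1(M;\integers)$. There is a compact oriented smooth
  $4$-manifold $V$ with $\partial V=Y'\sqcup -Y$, over which $\chi$ extends,
  such that the intersection forms on $H_2(V;\complexs_\chi)$ and
  $H_2(V;\complexs_{\chi^2})$ are identically zero.
\end{lemma}
\begin{proof}
  Choose smooth maps $p,p'\colon M\to\reals/\integers$ representing $u$ which
  have $Y$ and $Y'$ as their cooriented regular fibres over $0$. Let
  $M_u\to M$ be the $\integers$-covering classified by $u$. The lifts
  $\tilde p,\tilde p'\colon M_u\to\reals$ are proper, and their difference is
  bounded. For a large integer $N$, the set
  \[
    V:=\{\tilde p\ge0\}\cap\{\tilde p'\le N\}
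  \]
  is therefore a compact manifold with boundary $Y'\sqcup-Y$.

  Since $u$ vanishes on torsion elements, $M_u$ is homeomorphic to a circle
  bundle over a covering of $\#_r(S^1\times S^2)$. Both $\chi$ and $\chi^2$
  are non-trivial on the fibre, so the twisted homology of the fibre vanishes.
  By the Leray--Serre spectral sequence,
  \[
    H_*(M_u;\complexs_\chi)=H_*(M_u;\complexs_{\chi^2})=0.
  \]
  Intersection numbers of cycles in $V$ can be computed in $M_u$, so they are
  all zero.
\end{proof}

We will turn $V$ into a closed manifold and then apply the following theorem,
which is our only input from gauge theory.

\begin{theorem}[Nakamura {\cite[Theorem 1.1]{Nakamura}}]\label{theo:Nakamura}
  Let $X$ be a closed connected oriented smooth $4$-manifold, and let $l$ be a
  non-trivial bundle of infinite cyclic groups over $X$ with
  $w_1(l\otimes\reals)^2=0$. If the intersection form on
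  $H^2(X;l)/\mathrm{torsion}$ is definite, then it is diagonalizable over
  $\integers$.
\end{theorem}

The argument has three steps.
\begin{enumerate}
\item A delocalized index shows that the lens spaces in $\partial V$ occur in
  pairs with opposite orientations, so they can be glued to each other.
\item The Poincar\'e spheres which cannot be paired off in the same way are
  filled with $E_8$ plumbings.
\item By Lemma \ref{lem:bordism} these plumbings carry the whole twisted
  intersection form. By Theorem \ref{theo:Nakamura} there cannot be any.
\end{enumerate}

For a compact oriented $4$-manifold $V$ with a character
$\chi\in H^1(V;C)$, our delocalized index is the difference of twisted
signatures
\[
  \Ind_\rho(V):=\sign_\chi(V)-\sign_{\chi^2}(V).
\]

\begin{lemma}\label{lem:index}
  Suppose that $\partial V$ consists of $n_+$ copies of $L$, of $n_-$ copies
  of $-L$, and of copies of $\pm P$. If $\chi$ is injective on each
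  $\pi_1(L)$, then
  \[
    \lvert\Ind_\rho(V)\rvert=\tfrac12\lvert n_+-n_-\rvert.
  \]
\end{lemma}
\begin{proof}
  By \cite[Theorem 2.4]{APS}, $\Ind_\rho(V)$ equals
  $\rho_\chi(\partial V)-\rho_{\chi^2}(\partial V)$ up to a universal sign.
  Here $\rho$ is the $\rho$-invariant of the signature operator. It is
  additive under disjoint union, changes sign with the orientation, and is
  zero for the trivial character. In particular the copies of $\pm P$ do not
  contribute. For $L$ and either faithful character $\chi$,
  \cite[Proposition 2.12]{APS} gives, again up to a universal sign,
  \[
    \rho_{\chi^j}(L)=\frac14\sum_{n=1}^{3}
    \cot^2\Bigl(\frac{\pi n}{4}\Bigr)\bigl(1-i^{jn}\bigr).
  \]
  This is $\frac12$ for $j=1$ and $1$ for $j=2$.
\end{proof}

\begin{proposition}\label{prop:nu}
  If the spherical cross-sections $Y$ and $Y'$ of $M$ are dual to the same
  class in $H^1(M;\integers)$, then $\nu(Y)=\nu(Y')$.
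\end{proposition}
\begin{proof}
  Take $V$ as in Lemma \ref{lem:bordism} and attach $3$-handles along the
  connected sum spheres in its boundary. The boundary of the resulting
  manifold $V'$ is a disjoint union of copies of $\pm L$ and $\pm P$. The
  character $\chi$ extends to $V'$ and is injective on each $\pi_1(L)$. The
  map $H_2(V)\to H_2(V')$ is onto for any local coefficients, so the two
  twisted intersection forms of $V'$ are still zero. Thus $\Ind_\rho(V')=0$,
  and by Lemma \ref{lem:index} the manifolds $L$ and $-L$ occur equally often
  in $\partial V'$.

  Complex conjugation is an orientation preserving diffeomorphism of $L$ which
  inverts $a$. Using either this map or the identity, we glue the copies of
  $L$ to the copies of $-L$ so that the characters match. We also glue copies
  of $P$ to copies of $-P$ for as long as possible. There remain
  $d=\lvert\nu(Y)-\nu(Y')\rvert$ Poincar\'e spheres, all with the same
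  orientation. We fill them with $E_8$ plumbings, which are then all positive
  definite or all negative definite. The result is a closed oriented smooth
  $4$-manifold, and $\chi$ extends over it by the Mayer--Vietoris sequence.

  Suppose that $d>0$. Let $X$ be a component which contains $d'\ge1$ of the
  plumbings, and let $l$ be the bundle of infinite cyclic groups over $X$ with
  holonomy $\chi^2$. It is non-trivial, because each Poincar\'e sphere was
  split off from a copy of $L$, and that copy lies in the same component. The
  class $w_1=w_1(l\otimes\reals)$ is the reduction modulo $2$ of
  $\chi\in H^1(X;\integers/4)$. Therefore $w_1^2=\mathrm{Sq}^1w_1=0$.

  All hypersurfaces along which we have glued have finite fundamental group,
  so their first homology with coefficients in $l\otimes\reals$ vanishes.
  Consequently $H_2(X;l\otimes\reals)$ is spanned by classes from $V'$ and
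  classes from the plumbings. The former are orthogonal to all of these
  classes, so they are zero by Poincar\'e duality. As $l$ is trivial on the
  plumbings, the lattice $H_2(X;l)/\mathrm{torsion}$ contains $\pm d'E_8$
  with finite index. Since $E_8$ is unimodular, the two lattices are equal.
  This form is definite and not diagonalizable, which contradicts Theorem
  \ref{theo:Nakamura}.
\end{proof}

\begin{remark}
  Comparing two cross-sections inside an infinite cyclic covering is a
  classical device. Fr{\o}yshov \cite{Froyshov_h} and Levine and Ruberman
  \cite{LR} use it to define Floer theoretic invariants of $4$-manifolds,
  under hypotheses on the untwisted homology which $E_r$ does not satisfy. The
  first diagonalization theorem with local coefficients is also due to
  Fr{\o}yshov \cite{Froyshov_local}.
\end{remark}

\section{Positive scalar curvature smoothings}

It remains to construct the manifolds $M_k$. We will insert $S^1\times P$ into
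$S^1\times L$ along a circle which winds $k$ times around the first factor,
and then kill the binary icosahedral group
$\Pi:=\pi_1(P)\cong SL_2(\mathbb F_5)$.

\subsection{The fundamental group}

\begin{proposition}\label{prop:kill}
  For every sufficiently large $m$ there are $w_1,\dots,w_m\in C*\Pi$, each
  mapped to $a$ by the projection $C*\Pi\to C$, such that the kernel of this
  projection is the normal closure of $w_1^4,\dots,w_m^4$.
\end{proposition}

For the proof we consider a group $G$ with a subgroup $G_0$ of index two. We
call the elements of $G\setminus G_0$ \emph{odd}, and we assume that $w^4=1$
for every odd $w$. If $w$ is odd and $\phi(x):=wxw^{-1}$, then
$\phi^4=\mathrm{id}$, and expanding $(xw)^4=1$ gives
\begin{equation}\label{eq:split}
  x\,\phi(x)\,\phi^2(x)\,\phi^3(x)=1\qquad\text{for all }x\in G_0.
\end{equation}
In particular, if $x\in G_0$ commutes with an odd element, then $x^4=1$.

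Our commutator convention is $[x,y]=x^{-1}y^{-1}xy$. Recall that every group
has a largest locally nilpotent normal subgroup, its Hirsch--Plotkin radical.
We need the following result.

\begin{theorem}[Jabara and Traustason \cite{JT}]\label{theo:JT}
  Let $x$ be an element of odd order in an arbitrary group. If
  $[[[y,x],x],x]=1$ for all elements $y$ of the group, then $x$ lies in the
  Hirsch--Plotkin radical.
\end{theorem}

\begin{lemma}\label{lem:U}
  Let $g\in G_0$, let $\phi$ be conjugation by an odd element $w$, and put
  $h:=\phi(g)$. Let $U$ be the normal closure of $gh$ in $\langle g,h\rangle$.
  \begin{enumerate}[(a)]
  \item The subgroups $U$ and $\phi(U)$ commute elementwise.
  \item If the word $W$ has the same exponent sum in its two letters, then
    $\phi^2(W(g,h))=W(h^{-1},g^{-1})$.
  \item The group $U$ is nilpotent of class at most $2$. If it is finite of
    odd order, then $\phi$ inverts every element of $[U,U]$.
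  \end{enumerate}
\end{lemma}
\begin{proof}
  Put $g_j:=\phi^j(g)$, $\alpha:=g_0g_1$ and $\beta:=g_0g_3$. Applying
  \eqref{eq:split} to $g$ and to $g^{-1}$ gives
  $g_0g_1g_2g_3=1=g_3g_2g_1g_0$. Hence $\phi^2$ inverts $\alpha$ and $\beta$.
  It also inverts $\beta^{-1}\alpha=g_3^{-1}g_1$. This says that
  $\beta\alpha^{-1}=\alpha^{-1}\beta$, so $\alpha$ and $\beta$ commute.

  Replacing $w$ by the odd element $g^nw$ replaces $\alpha$ by
  $g^n\alpha g^{-n}$ and does not change $\beta$. Therefore the groups
  \[
    U=\langle g^n\alpha g^{-n}\mid n\in\integers\rangle
    \quad\text{and}\quad
    U':=\langle g^n\beta g^{-n}\mid n\in\integers\rangle
  \]
  commute elementwise. Since $U'$ is the normal closure of $g_0g_3$ in
  $\langle g_0,g_3\rangle$, we have $\phi(U')=U$. The group $\phi(U)$ is
  generated by the conjugates of
  \[
    g_1g_2=(g_3g_0)^{-1}=g^{-1}\beta^{-1}g\in U'
  \]
  under the powers of $g_1=g^{-1}\alpha$. As $g_1$ acts on $U'$ like $g^{-1}$,
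  we get $\phi(U)=U'$. This proves (a).

  The element $g_2=h^{-1}(g_1g_2)$ acts on $U$ like $h^{-1}$, because
  $g_1g_2\in U'$. Thus
  \[
    \phi^2\bigl(g^n(gh)g^{-n}\bigr)=h^{-n}(h^{-1}g^{-1})h^{n}.
  \]
  In the free group on two letters, every word as in (b) is a product of the
  words $g^n(gh)g^{-n}$ and their inverses. This proves (b).

  The subgroup $Z:=U\cap U'$ is $\phi$-invariant and central in $U$. For
  $x\in U$, equation \eqref{eq:split} and (a) give
  \[
    x\phi^2(x)=\bigl(\phi(x)\phi^3(x)\bigr)^{-1}\in Z.
  \]
  So the automorphism $\phi^2$ induces the inversion on $U/Z$, and $U/Z$ is
  abelian. It follows that $U$ has class at most $2$, and that
  $\phi^2[x,y]=[x^{-1},y^{-1}]=[x,y]$ for $x,y\in U$. For
  $e\in[U,U]\subset Z$, equation \eqref{eq:split} now reads
  $(e\phi(e))^2=1$, where $e\phi(e)\in U$. This proves (c).
\end{proof}

\begin{lemma}\label{lem:class2}
  Let $g\in G_0$ satisfy $g^5=1$ and be conjugate to $g^{-1}$ in $G_0$. For
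  every odd $w$, the group $\langle g,wgw^{-1}\rangle$ is nilpotent of class
  at most $2$ and has exponent dividing $5$.
\end{lemma}
\begin{proof}
  Let $\phi$, $h$ and $U$ be as in Lemma \ref{lem:U}, and put
  $Q:=\langle g,h\rangle$. By hypothesis there is an odd element $v$ with
  $vgv^{-1}=h^{-1}$. So Lemma \ref{lem:U} also applies to $v$ and to the
  normal closure $\tilde U$ of $gh^{-1}$ in $Q$. In $Q/U\tilde U$ we have
  $g=h=g^{-1}$, hence $Q=U\tilde U$. By Fitting's theorem $Q$ is nilpotent.
  Being generated by $g$ and $h$, it is a finite $5$-group.

  By Lemma \ref{lem:U}(c), $\phi$ inverts $e$ and $geg^{-1}$ for every
  $e\in[U,U]$. This gives $heh^{-1}=geg^{-1}$. Since $gh\in U$ centralizes
  $[U,U]$, so does $g^2$, and therefore so do $g$ and $h$. Thus $[U,U]$ is
  central in $Q$. The same holds for $[\tilde U,\tilde U]$. The quotients
  $Q/U$ and $Q/\tilde U$ are cyclic, so $[Q,Q]\subset U\cap\tilde U$, and
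  \[
    [[Q,Q],Q]\subset[U,U]\,[\tilde U,\tilde U]
  \]
  is central. Hence $Q$ has class at most $3$, and triple commutators in $Q$
  are multiplicative in each of their three entries.

  Consider $e:=[[g,h],gh^{-1}]\in[\tilde U,\tilde U]$. By Lemma
  \ref{lem:U}(c), conjugation by $v$ inverts $e$. By Lemma \ref{lem:U}(b),
  \[
    w^2ew^{-2}=[[h^{-1},g^{-1}],h^{-1}g]=e^{-1}.
  \]
  So $e$ commutes with the odd element $vw^2$. It follows that $e^4=1$, and
  hence $e=1$. Exchanging the roles of $v$ and $w$ gives $[[g,h],gh]=1$. As
  $gh$ and $gh^{-1}$ generate $Q$ modulo $[Q,Q]$, the commutator $[g,h]$ is
  central. So $Q$ has class at most $2$. In such a group the elements with
  $x^5=1$ form a subgroup, which proves the claim about the exponent.
\end{proof}

\begin{lemma}\label{lem:radical}
  Every $g$ as in Lemma \ref{lem:class2} lies in the Hirsch--Plotkin radical
  $R$ of $G$.
\end{lemma}
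\begin{proof}
  First let $x\in G_0$ satisfy $x^5=1$ and $wxw^{-1}=x^{\pm2}$ for some odd
  $w$. Then $w^2\in G_0$ conjugates $x$ to $x^{-1}$, so Lemma
  \ref{lem:class2} applies to $x$. Given $y\in G$, one of $y$ and $yw$ is odd,
  and the two corresponding conjugates of $x$ generate the same cyclic group.
  Hence $\langle x,yxy^{-1}\rangle$ has class at most $2$ for \emph{every}
  $y\in G$. Since $[y,x]\in\langle x,y^{-1}xy\rangle$, we get
  $[[[y,x],x],x]=1$. By Theorem \ref{theo:JT}, $x\in R$.

  Now let $\phi$ be conjugation by an arbitrary odd element, and put
  $\alpha:=g\phi(g)$. By Lemma \ref{lem:class2} we have $\alpha^5=1$. By
  Lemma \ref{lem:U}, $\alpha$ commutes with $\phi(\alpha)$, and
  $\phi^2(\alpha)=\alpha^{-1}$. So $\langle\alpha,\phi(\alpha)\rangle$ is a
  vector space over $\mathbb F_5$ on which $\phi$ acts with $\phi^2=-1$. It is
  spanned by eigenvectors with eigenvalues $\pm2$, and these lie in $R$ by the
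  first paragraph. Thus $g\phi(g)\in R$.

  Applying this to the odd elements $w$ and $v$ in the proof of Lemma
  \ref{lem:class2}, we find $gh\in R$ and $gh^{-1}\in R$. Therefore
  $g^2\in R$, and so $g\in R$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:kill}]
  Let $G$ be the quotient of $C*\Pi$ by the relations $w^4=1$ for all $w$
  which project to $a$. Their inverses are the elements which project to
  $a^{-1}$. So our standing assumption holds, with $G_0$ the preimage of
  $\{\pm1\}\subset C$.

  The matrix $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ has
  order $5$ in $\Pi=SL_2(\mathbb F_5)$ and generates $\Pi$ as a normal
  subgroup. Conjugation by $\mathrm{diag}(2,3)$ inverts it. By Lemma
  \ref{lem:radical}, the image of $\Pi$ in $G$ lies in a locally nilpotent
  subgroup. This image is finite and perfect, so it is trivial. As $\Pi$ is
  finite, finitely many of the relations $w^4=1$ already kill it. Conversely,
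  each $w^4$ lies in the kernel of $C*\Pi\to C$. Finally, we can increase $m$
  by adding copies of the word $a$.
\end{proof}

\begin{remark}
  An automorphism satisfying \eqref{eq:split} is called $4$-splitting. Groups
  with such automorphisms were studied by Jabara \cite{Jabara}, and we make no
  claim of priority for the three lemmas above.
\end{remark}

\subsection{The manifolds}

Let $N$ and $N'$ be oriented $4$-manifolds with framed circles $c$ and $c'$ in
their interiors. Their \emph{circle sum} is obtained by removing the two
tubular neighbourhoods $S^1\times D^3$ and gluing the new boundaries by the
identity of $S^1$ times a reflection of $S^2$. Its fundamental group is the
quotient of $\pi_1(N)*\pi_1(N')$ by the relation $c=c'$. The trace of this
operation consists of one $1$-handle and one $2$-handle. So a circle sum is a
composition of two surgeries, of codimension $4$ and $3$.

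Hopf fibres in $S^1\times L$ or $[0,1]\times L$ will always carry a framing
which is invariant under the Hopf action. With this convention, $E_{m+1}$ is
the circle sum of $B_0:=S^1\times L$ with $m$ further copies of
$S^1\times L$, taken along $m$ disjoint Hopf fibres $a_1,\dots,a_m$ of $B_0$
and one Hopf fibre in each further copy.

Fix $m$ and $w_1,\dots,w_m$ as in Proposition \ref{prop:kill}. Put $r:=m+1$
and $\Gamma:=\pi_1(B_0)=\integers\times C$. For $k\ge1$ we construct $M_k$ in
three steps.

\medskip\noindent\emph{Inserting $S^1\times P$.}
Choose an embedding $\iota$ of $S^1\subset\complexs$ into a coordinate ball of
$L$. For small $\epsilon>0$ the map
\[
  S^1\times D^3\to B_0,\qquad (z,x)\mapsto(z^k,\iota(z)+\epsilon x)
\]
is an embedding. Let $B^\circ$ be the complement of the interior of its image,
and let $P^\circ$ be $P$ with an open ball removed. Set
\[
  B_k:=B^\circ\cup_{S^1\times S^2}(S^1\times P^\circ).
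\]
This is a circle sum of $S^1\times L$ and $S^1\times P$. The projection
$B^\circ\to S^1$ extends by $(z,x)\mapsto z^k$ to a fibre bundle
$B_k\to S^1$ with fibre $L\# kP$. The quotient of $\pi_1(B_k)$ by the normal
closure of $\Pi$ is $\Gamma$. Using the summand $L$ and one summand $P$, we
represent $w_1,\dots,w_m$ by disjoint embedded circles in a single fibre. We
denote these circles by the same letters.

\medskip\noindent\emph{Framing the circles.}
By Freedman's theorem \cite[Corollary 9.3C]{FQ}, $P$ bounds a compact
contractible topological $4$-manifold $\Delta$. Write
$\partial\Delta=P^\circ\cup(S^2\times[0,1])\cup D^3$. Then
\[
  T:=(B^\circ\times[0,1])\cup_{S^1\times S^2\times[0,1]}(S^1\times\Delta)
\]
is a topological bordism between $B_k$ and $B_0$. It has fundamental group
$\Gamma$, and $\pi_1(B_k)\to\Gamma$ is the quotient map above.

The complement of an interior point of $\Delta$ is smoothable
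\cite[Section 8.2]{FQ}. Hence $T$ is a smooth bordism away from one interior
circle, whose removal does not change the fundamental group. In this smooth
part, $w_i$ is homotopic to $a_i$. As $\dim T=5$, general position gives
disjoint smoothly embedded annuli $A_i$ joining $w_i$ to $a_i$. The framing of
$a_i$ extends to a tubular neighbourhood $S^1\times D^3\times[0,1]$ of $A_i$.
We give $w_i$ the framing induced at the other end.

\medskip\noindent\emph{Imposing the relations.}
Let $Z_k$ be the circle sum of $B_k$ with $m$ copies of $[0,1]\times L$, where
$w_i$ is matched with an interior Hopf fibre of the $i$-th copy. Define $Z_0$
in the same way from $B_0$ and the circles $a_i$. For all $k\ge0$, let $M_k$
be obtained from $Z_k$ by gluing $\{0\}\times L$ to $\{1\}\times L$ in each of
the $m$ copies. It is a closed oriented smooth manifold, and $M_0=E_r$.

\begin{lemma}\label{lem:homeo}
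  There is a homeomorphism $Z_k\to Z_0$ which is the identity on the boundary.
\end{lemma}
\begin{proof}
  Let $T'$ be the complement in $T$ of the open tubular neighbourhoods of the
  annuli $A_i$, and let $B_k'$ and $B_0'$ be its two ends. Let $N$ be the
  complement of an open tubular neighbourhood of the chosen Hopf fibre in
  $[0,1]\times L$. Gluing $m$ copies of $N\times[0,1]$ to $T'$ gives a
  topological bordism $H$ between $Z_k$ and $Z_0$ which is a product along
  their boundaries. We show that $H$ is an $s$-cobordism.

  A circle sum with $[0,1]\times L$ along a circle $c$ adds exactly the
  relation $c^4=1$ to the fundamental group. So
  $\pi_1(Z_0)=\pi_1(H)=\Gamma$, and by Proposition \ref{prop:kill} also
  \[
    \pi_1(Z_k)=\pi_1(B_k)/\langle\!\langle w_1^4,\dots,w_m^4\rangle\!\rangle
    =\pi_1(B_k)/\langle\!\langle\Pi\rangle\!\rangle=\Gamma.
  \]
  These identifications are induced by the inclusions.

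  The parts which we removed from $T$ and the parts which we inserted are
  product bordisms. For $j\in\{0,k\}$, the Mayer--Vietoris sequence thus gives
  \[
    H_*(H,Z_j;\integers\Gamma)\cong H_*(T',B_j';\integers\Gamma)
    \cong H_*(T,B_j;\integers\Gamma).
  \]
  By excision, the last group is the homology of $S^1\times(\Delta,D^3)$ or of
  $S^1\times(\Delta,P^\circ)$, with coefficients pulled back from $S^1$. It is
  zero, because $\Delta$, $D^3$ and $P^\circ$ are acyclic. Hence $H$ is an
  $h$-cobordism.

  Since the annuli have codimension $3$, we have
  $\pi_1(T')=\pi_1(B_0')=\Gamma$. So $B_0'\subset T'$ is a homotopy
  equivalence as well. The sum formula for Whitehead torsion gives
  \[
    \tau(H,Z_0)=\tau(T',B_0')=\tau(T,B_0)\in\Wh(\Gamma).
  \]
  It also shows that $\tau(T,B_0)$ is the image of
  $\tau(S^1\times\Delta,S^1\times D^3)\in\Wh(\integers)=0$.

  The group $\Gamma$ is finitely generated abelian, hence good in the sense of
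  Freedman and Quinn. A compact $5$-dimensional topological $s$-cobordism with
  good fundamental group, which is a product along the boundary, is a product
  relative to that boundary \cite[Theorem 7.1A]{FQ}. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
  (i) The homeomorphism of Lemma \ref{lem:homeo} descends to a homeomorphism
  $M_k\to M_0=E_r$.

  (ii) For $k\ge1$, the manifold $M_k$ is obtained by circle sums from the
  disjoint union of $S^1\times P$ and $r$ copies of $S^1\times L$. For $k=0$
  we omit $S^1\times P$. These products have positive scalar curvature, and
  this property is preserved by surgeries of codimension at least $3$
  \cite{GL,SY}. Moreover, by \cite[Corollary 1.4]{ADH} there is a constant
  $\Lambda>0$ such that the Yamabe invariant satisfies
  $\sigma(N')\ge\min\{\sigma(N),\Lambda\}$ whenever $N'$ is obtained from a
  closed $4$-manifold $N$ by such a surgery. As the initial manifold is the
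  same for all $k\ge1$, we get a uniform positive lower bound.

  (iii) Let $Y_0\cong L\# kP$ be a fibre of $B_k\to S^1$ which misses the
  tubular neighbourhoods of the $w_i$. Let $Y_1,\dots,Y_m\cong L$ be the
  hypersurfaces of $M_k$ along which the boundary of $Z_k$ was glued up. These
  $m+1$ hypersurfaces are pairwise disjoint. Each $\pi_1(L)$ maps
  isomorphically onto $C\subset\pi_1(Z_k)$, and $\pi_1(M_k)$ is an iterated
  HNN extension of $\pi_1(Z_k)$ over $C$. So the $Y_i$ are spherical
  cross-sections, with
  \[
    \nu(Y_0)=k,\qquad \nu(Y_1)=\dots=\nu(Y_m)=0.
  \]
  The generator of $\integers\subset\Gamma$ and the $m$ stable letters form a
  basis of $H_1(M_k;\integers)$ modulo torsion. Their intersection matrix with
  $Y_0,\dots,Y_m$ is triangular with diagonal entries $\pm1$. Hence the
  classes $u_0,\dots,u_m$ dual to the $Y_i$ form a basis of
  $H^1(M_k;\integers)$.

  Taking suitably cooriented parallel copies of the $Y_i$, we represent an
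  arbitrary class $\sum n_iu_i$ by a spherical cross-section with $\nu=n_0k$.
  By Proposition \ref{prop:nu}, every spherical cross-section dual to this
  class has the same value of $\nu$. Therefore $I(M_k)=k\integers$, and the
  $M_k$ are pairwise non-diffeomorphic.
\end{proof}

\begin{remark}
  Killing the fundamental group of $P$ inside $S^1\times P$ goes back to
  Scharlemann \cite{Scharlemann}, who used an ordinary surgery. Cappell and
  Shaneson \cite{CS} let a torsion relation kill an unwanted subgroup in their
  construction of an exotic $\reals P^4$. With relations $w^2=1$, the analogue
  of Proposition \ref{prop:kill} is elementary. However, $L$ would then be
  replaced by $\reals P^3$, on which the hypothesis $w_1^2=0$ of Theorem
  \ref{theo:Nakamura} fails. This is the reason for working with elements of
  order four.
\end{remark}

\begin{remark}
  We have not computed how large $r$ has to be. Our invariant needs both
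  torsion in the fundamental group and a non-zero first Betti number. In
  particular, it does not decide whether a closed simply connected
  $4$-manifold can have two positive scalar curvature smoothings.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ADH} B.~Ammann, M.~Dahl and E.~Humbert, \emph{Smooth Yamabe invariant
  and surgery}, J. Differential Geom. \textbf{94} (2013), 1--58.

\bibitem{APS} M.~F.~Atiyah, V.~K.~Patodi and I.~M.~Singer, \emph{Spectral
  asymmetry and Riemannian geometry. II}, Math. Proc. Cambridge Philos. Soc.
  \textbf{78} (1975), 405--432.

\bibitem{BLM} R.~H.~Bamler, C.~Li and C.~Mantoulidis, \emph{Decomposing
  $4$-manifolds with positive scalar curvature}, Adv. Math. \textbf{430}
  (2023), 109231.

\bibitem{Baykur} R.~\.{I}.~Baykur, \emph{Exotic smooth structures on
  nonorientable $4$-manifolds}, arXiv:2611.21967 (2026).

\bibitem{CS} S.~E.~Cappell and J.~L.~Shaneson, \emph{Some new four-manifolds},
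  Ann. of Math. (2) \textbf{104} (1976), 61--72.

\bibitem{FQ} M.~H.~Freedman and F.~Quinn, \emph{Topology of $4$-manifolds},
  Princeton Mathematical Series 39, Princeton University Press, 1990.

\bibitem{Froyshov_h} K.~A.~Fr{\o}yshov, \emph{Monopole Floer homology for
  rational homology $3$-spheres}, Duke Math. J. \textbf{155} (2010), 519--576.

\bibitem{Froyshov_local} K.~A.~Fr{\o}yshov, \emph{$4$-manifolds and
  intersection forms with local coefficients}, J. Differential Geom.
  \textbf{91} (2012), 233--259.

\bibitem{Gompf} R.~E.~Gompf, \emph{Stable diffeomorphism of compact
  $4$-manifolds}, Topology Appl. \textbf{18} (1984), 115--120.

\bibitem{GL} M.~Gromov and H.~B.~Lawson, \emph{The classification of simply
  connected manifolds of positive scalar curvature}, Ann. of Math. (2)
  \textbf{111} (1980), 423--434.

\bibitem{HKT} I.~Hambleton, M.~Kreck and P.~Teichner, \emph{Nonorientable
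  $4$-manifolds with fundamental group of order $2$}, Trans. Amer. Math. Soc.
  \textbf{344} (1994), 649--665.

\bibitem{Jabara} E.~Jabara, \emph{Groups admitting a $4$-splitting
  automorphism}, Rend. Circ. Mat. Palermo (2) \textbf{45} (1996), 84--92.

\bibitem{JT} E.~Jabara and G.~Traustason, \emph{Left $3$-Engel elements of odd
  order in groups}, Proc. Amer. Math. Soc. \textbf{147} (2019), 1921--1927.

\bibitem{KT} R.~C.~Kirby and L.~R.~Taylor, \emph{Pin structures on
  low-dimensional manifolds}, in: Geometry of low-dimensional manifolds 2,
  London Math. Soc. Lecture Note Ser. 151, Cambridge University Press, 1990,
  177--242.

\bibitem{LR} A.~S.~Levine and D.~Ruberman, \emph{Heegaard Floer invariants in
  codimension one}, Trans. Amer. Math. Soc. \textbf{371} (2019), 3049--3081.

\bibitem{Nakamura} N.~Nakamura, \emph{$\mathrm{Pin}^-(2)$-monopole equations
  and intersection forms with local coefficients of four-manifolds}, Math.
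  Ann. \textbf{357} (2013), 915--939.

\bibitem{PSZ} P.~Piazza, T.~Schick and V.~F.~Zenobi, \emph{On positive scalar
  curvature bordism}, Comm. Anal. Geom. \textbf{30} (2022); preprint 2019.

\bibitem{Ruberman} D.~Ruberman, \emph{Positive scalar curvature,
  diffeomorphisms and the Seiberg--Witten invariants}, Geom. Topol. \textbf{5}
  (2001), 895--924.

\bibitem{Scharlemann} M.~Scharlemann, \emph{Constructing strange manifolds
  with the dodecahedral space}, Duke Math. J. \textbf{43} (1976), 33--40.

\bibitem{SY} R.~Schoen and S.-T.~Yau, \emph{On the structure of manifolds with
  positive scalar curvature}, Manuscripta Math. \textbf{28} (1979), 159--183.

\bibitem{Witten} E.~Witten, \emph{Monopoles and four-manifolds}, Math. Res.
  Lett. \textbf{1} (1994), 769--796.

\end{thebibliography}
\end{document}
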